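\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\rep}{\overline{\rho}}
\newcommand{\N}{\mathrm{N}}
\DeclareMathOperator{\Jac}{Jac}

\title{\bf Small prime divisors and asymptotic Fermat for signatures $(p,q,r)$, $(p,p,r)$ and $(2p,2p,r)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix distinct odd primes $q,r$ and a totally real field $K$. We prove an unconditional dichotomy for the primitive solutions of $Ax^p+By^q=Cz^r$ over $K$ when $p$ is a large prime. Apart from the primes dividing $Aqr$, either every prime of norm at most $p^{\delta}$ divides $x$, or none does. The same holds for $xy$ in signature $(p,p,r)$. The proof uses a Frey abelian variety without wild ramification at $2$, and needs no class number hypothesis and no computation of newforms. As a consequence, for every odd prime $r$ and all large $p$, the equation $x^p+y^p=z^r$ has no non-trivial primitive integer solutions with $2\mid xy$ and $r\nmid xy$. We also prove the asymptotic Fermat conjecture, with no restriction on the solutions, for $Ax^{2p}+By^{2p}=Cz^r$ whenever $ABC$ is odd, $|C|>1$ and $8\nmid A+B$.
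\end{abstract}

\section{Introduction}

\subsection{Historical background}
Since Wiles' proof of Fermat's Last Theorem \cite{W}, the modular method has been the main tool for studying the generalized Fermat equation
\begin{equation}\label{gfe}
Ax^p+By^q=Cz^r .
\end{equation}
Here $A,B,C$ are fixed and non-zero, and $(p,q,r)$ is the \emph{signature}. We call an integral solution \emph{non-trivial} if $xyz\neq0$, and \emph{primitive} if $Ax$, $By$, $Cz$ are pairwise coprime. For a single signature, the basic result is the following \cite{DG}.

\begin{theorem}[Darmon and Granville]\label{DG}
If $1/p+1/q+1/r<1$, then \eqref{gfe} has finitely many primitive solutions in $\Z$.
\end{theorem}

The Fermat--Catalan conjecture predicts that the number of triples $(x^p,y^q,z^r)$ remains finite when the exponents vary. Frey elliptic curves give access to a few infinite families of signatures, such as $(p,p,2)$ and $(p,p,3)$, which Darmon and Merel \cite{DM} treated for $A=B=C=1$. They have also been applied to $x^{2p}+y^{2p}=z^r$, by Bennett \cite{Ben} for $r=5$ and by Anni and Siksek \cite{AS} for $r\le13$.

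Darmon \cite{D2} proposed to reach the remaining signatures through abelian varieties with real multiplication; see \cite{CK2} for a survey. His program meets three difficulties. The Frey variety must be shown to be modular, its mod $p$ representation must be shown to be irreducible, and the Hilbert newforms produced by level lowering must be eliminated. The last step is usually a computation, which is feasible only for very small $q$ and $r$. Two of the principal results in signature $(p,p,r)$ are the following, from \cite{BCDF} and \cite{CK} respectively.

\begin{theorem}[Billerey, Chen, Dieulefait and Freitas]\label{BCDF}
Let $r\ge5$ be a regular prime. For all sufficiently large primes $p$, the equation $x^p+y^p=z^r$ has no non-trivial primitive integer solutions with $2\nmid xy$ and $r\mid xy$.
\end{theorem}

\begin{theorem}[Chen and Koutsianas]\label{CK}
For $n\ge3$, the equation $x^n+y^n=z^5$ has no non-trivial primitive integer solutions in either of the following cases:
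\begin{enumerate}
\item $2\nmid xy$ and $5\mid xy$;
\item $2\mid xy$ and $5\nmid xy$.
\end{enumerate}
\end{theorem}

\subsection{Our results}
We prove statements of this kind for all odd prime values of the fixed exponents, all coefficients and all totally real fields.

\begin{theorem}[Main Theorem for $(p,q,r)$]\label{main1}
Let $K$ be a totally real field, let $A,B,C\in\cO_K$ be non-zero, and let $q,r$ be distinct odd primes. There are constants $p_0$ and $\delta>0$, depending only on these data, with the following property. If $p>p_0$ is prime and $(x,y,z)\in\cO_K^3$ is a non-trivial primitive solution of $Ax^p+By^q=Cz^r$, then one of the following holds:
\begin{enumerate}
\item every prime $\fl$ of $K$ with $\N\fl\le p^{\delta}$ divides $Ax$;
\item no prime $\fl\nmid Aqr$ of $K$ with $\N\fl\le p^{\delta}$ divides $x$.
\end{enumerate}
\end{theorem}

For most coefficients the first alternative cannot occur.

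\begin{theorem}\label{coeff}
In the setting of Theorem \ref{main1}, suppose that $BC$ is not a unit, and fix a prime $\fl\nmid Aqr$ of $K$. For all sufficiently large primes $p$, there are no non-trivial primitive solutions with $\fl\mid x$. In particular, if $K=\Q$ and $A$ is odd, then $x$ must be odd.
\end{theorem}

For $A=B=C=1$ we obtain the following part of the Fermat--Catalan conjecture.

\begin{theorem}\label{FC}
Let $q,r$ be distinct odd primes, and let $\ell_1,\ell_2$ be distinct primes with $\ell_1\nmid qr$. The equation $x^n+y^q=z^r$ has only finitely many non-trivial primitive integer solutions $(x,y,z,n)$ with $n\ge3$, $\ell_1\mid x$ and $\ell_2\nmid x$.
\end{theorem}

\begin{remark}
One may take $x\equiv\pm2\pmod 6$, for example. By letting $\ell_1,\ell_2$ range over a large finite set, we get finiteness, with $n$ varying, for $x$ in a union of residue classes of density arbitrarily close to $1$. We do not prove the Fermat--Catalan conjecture for these signatures in full. The two alternatives in Theorem \ref{main1} are the behaviours of the trivial solutions $(0,1,1)$ and $(1,0,1)$, and our method excludes neither of them when $A=B=C=1$.
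\end{remark}

There is a parallel statement when two of the exponents are large.

\begin{theorem}[Main Theorem for $(p,p,r)$]\label{main2}
Let $K$ be a totally real field, let $A,B,C\in\cO_K$ be non-zero, and let $r$ be an odd prime. There are constants $p_0$ and $\delta>0$, depending only on these data, with the following property. If $p>p_0$ is prime and $(x,y,z)\in\cO_K^3$ is a non-trivial primitive solution of $Ax^p+By^p=Cz^r$, then one of the following holds:
\begin{enumerate}
\item every prime $\fl$ of $K$ with $\N\fl\le p^{\delta}$ divides $ABxy$;
\item no prime $\fl\nmid ABr$ of $K$ with $\N\fl\le p^{\delta}$ divides $xy$.
\end{enumerate}
\end{theorem}

For large $p$, this extends Theorem \ref{CK} (ii) from $r=5$ to every $r$, regular or not.

\begin{theorem}\label{ppr}
Let $r$ be an odd prime. For all sufficiently large primes $p$, the equation $x^p+y^p=z^r$ has no non-trivial primitive integer solutions with $2\mid xy$ and $r\nmid xy$.
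\end{theorem}

When the large exponents are even, both alternatives can often be ruled out. No condition on the solutions then remains.

\begin{theorem}\label{even}
Let $K$ be a totally real field with a prime $\fP$ of norm $2$, and let $r$ be an odd prime. Suppose that $A,B,C\in\cO_K$ satisfy:
\begin{enumerate}
\item $\fP\nmid ABC$;
\item $-AB$ is not a square modulo $\fP^r$;
\item $C$ is not a unit.
\end{enumerate}
Then, for all sufficiently large primes $p$, the equation $Ax^{2p}+By^{2p}=Cz^r$ has no non-trivial primitive solutions in $\cO_K$.
\end{theorem}

\begin{theorem}\label{evenQ}
Let $r$ be an odd prime, and let $A,B,C$ be odd integers with $|C|>1$ and $8\nmid A+B$. The equation $Ax^{2n}+By^{2n}=Cz^r$ has only finitely many non-trivial primitive integer solutions $(x,y,z,n)$ with $n\ge2$.
\end{theorem}

\begin{remark}
This applies to $x^{2p}+y^{2p}=Cz^r$ for every odd $C>1$. If all prime factors of $C$ are $1$ modulo $4$ and $p\nmid 2r$, this equation has primitive solutions in every $\Z_\ell$. Indeed, take $(\sqrt{-1},1,0)$ when $\ell\mid C$, and otherwise take $y=0$ and suitable powers of $C$ for $x$ and $z$.
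\end{remark}

The proofs use a hypergeometric abelian variety whose local monodromy has eigenvalues of odd order, so that $2$ behaves like any other good prime. If its mod $p$ representation is reducible, it has potentially multiplicative reduction at every small prime. If the representation is irreducible, it has multiplicative reduction at no small prime outside a fixed set. We therefore never need to decide which case occurs.

\subsection{Recent progress}
Golfieri Madriaga and Pacetti \cite{GP} have recast Darmon's program in terms of hypergeometric motives. Pacetti and Villagra Torcomian \cite{PV} apply this to signature $(5,p,3)$, and the role of the trivial solutions is studied in \cite{CPV}. The preprint \cite{Leg} obtains asymptotic results for certain primes $r$ without a regularity hypothesis.

It is shown in \cite{Mod} that, for every signature, at least one of the Frey motives is modular. We need a specified one, over an arbitrary totally real field, but we may discard finitely many fibres. We give a direct proof of this in Lemma \ref{modular}.

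\subsection{Notational conventions}
For a prime $\fl$ of a number field $F$, we write $v_\fl$ for its valuation and $\N\fl$ for its absolute norm. The absolute Galois group of $F$ is $G_F$. We regard $\overline\Q$ as a subfield of $\mathbb{C}$, and fix an embedding $\overline\Q\to\overline\Q_\ell$ for each prime $\ell$.

An abelian variety $J/F$ has \emph{real multiplication} if $\cO_E\subseteq\mathrm{End}_F(J)$ for a totally real field $E\subset\overline\Q$ of degree $\dim J$. The chosen embeddings then give a compatible system
\[
\rho_{J,\ell}:G_F\to\mathrm{GL}_2(\overline\Q_\ell)
\]
with cyclotomic determinant \cite{Rib}. The reductions $\rep_{J,\ell}$ take values in $\mathrm{GL}_2(\overline\F_\ell)$, so irreducible always means absolutely irreducible. For $F$ totally real, $J$ is \emph{modular} if one, and hence every, $\rho_{J,\ell}$ arises from a Hilbert newform of parallel weight $2$. \emph{Multiplicative} reduction means semistable, totally toric reduction. We say that $J[p]$ is \emph{finite at} $\fl$ if it extends to a finite flat group scheme over the integers of $F_\fl$. For $\fl\nmid p$ this means that it is unramified.

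\section{Preliminaries}

\subsection{Hypergeometric abelian varieties}
The varieties below are Darmon's hypergeometric abelian varieties \cite{D1,D2}. We present them through a dihedral action, as in \cite{TTV} and \cite{BM}, because this makes their reduction at $2$ easy to see.

Let $\alpha,\beta\in[0,1)$ be rational numbers with odd, coprime denominators, and with $\alpha\ne0$. Let $N$ be the product of the denominators, and put
\[
i=N(\alpha-\beta),\qquad j=N(\alpha+\beta),\qquad k=N\beta .
\]
Both $i$ and $j$ are coprime to $N$. For $t\ne0,1$, let $X_t$ be the smooth projective curve
\begin{equation}\label{curve}
w^N=g(u),\qquad g(u)=\Big(\frac{u}{u-t}\Big)^{i}(1-u)^{j}(1-t)^{-k}.
\end{equation}
The function $g$ has orders $i,-i,j,-j$ at $u=0,t,1,\infty$. Hence the cover is totally ramified at these four points, and $X_t$ has genus $N-1$. Being a tame cover with disjoint branch sections, it is smooth and proper over $\Z[1/N,\,t,\,1/t(1-t)]$.

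Let $\zeta$ be the complex $N$-th root of unity of argument $2\pi/N$, and put $E=\Q(\zeta+\zeta^{-1})$. The curve has the automorphisms
\[
\sigma(u,w)=(u,\zeta w),\qquad \iota(u,w)=\Big(\frac{u-t}{u-1},\frac1w\Big).
\]
The second is well defined because $g(u)\,g\big(\frac{u-t}{u-1}\big)=(1-t)^{j-i-2k}=1$. We have $\iota^2=1$ and $\iota\sigma\iota=\sigma^{-1}$. Let $P$ be the identity component of the kernel of $\Phi_N(\sigma)$ on $\Jac(X_t)$, where $\Phi_N$ is the cyclotomic polynomial, and define
\[
J_{\alpha,\beta}(t)=(1+\iota)P .
\]
This is an abelian subvariety of $\Jac(X_t)$ defined over $\Q(t)$. The endomorphism $\sigma+\sigma^{-1}$ gives an action of $\cO_E$ on it, defined over $E(t)$.

\begin{lemma}\label{monodromy}
The variety $J_{\alpha,\beta}(t)$ has dimension $[E:\Q]$. The local monodromies $T_0,T_1,T_\infty$ on its first homology, normalized so that $T_0T_1T_\infty=1$, lie in $\mathrm{SL}_2(E)$ and have traces
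\[
2,\qquad 2\cos2\pi\beta,\qquad 2\cos2\pi\alpha .
\]
\end{lemma}

\begin{proof}
Since there are four branch points, $H_1(P,\Q)$ has dimension $2$ over $\Q(\zeta)$. The involution $\iota$ is semilinear, so its fixed space is an $E$-form of $H_1(P,\Q)$. This gives the dimension. The monodromy preserves the polarization, and so has determinant $1$ over $E$.

It remains to find one eigenvalue of each matrix. Consider the regularized integrals of $g(u)^{1/N}du$ from $0$ to $t$, from $t$ to $1$, and from $0$ to $1$. Near $t=0,1,\infty$ respectively, they equal $t$, $(1-t)^{1+\beta}$ and $t^{-\alpha}$ times a holomorphic function whose leading term is a non-zero beta value. The traces follow.
\end{proof}

\begin{remark}\label{rigid}
Let $T,T'\in\mathrm{SL}_2$ over an algebraically closed field, and suppose that $T,T',TT'$ have traces $2,b,a$. The commutator of $T$ and $T'$ has trace $2+(a-b)^2$. Thus the pair is irreducible exactly when $a\ne b$, and it is then determined up to conjugacy by $a$ and $b$. In particular $T_0\ne1$ in Lemma \ref{monodromy}.
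\end{remark}

In the next two lemmas, $F\supseteq E$ is a number field, $t\in F\setminus\{0,1\}$ and $J=J_{\alpha,\beta}(t)$.

\begin{lemma}\label{tame}
Let $\fl\nmid N$ be a prime of $F$, possibly above $2$.
\begin{enumerate}
\item $J$ has good reduction at $\fl$ in each of the following cases:
\begin{itemize}
\item $v_\fl(t)=v_\fl(1-t)=0$;
\item $v_\fl(t)<0$ and $\alpha v_\fl(t)\in\Z$;
\item $\beta\neq0$, $v_\fl(1-t)>0$ and $\beta v_\fl(1-t)\in\Z$.
\end{itemize}
\item Suppose that $m=v_\fl(t)>0$, or that $\beta=0$ and $m=v_\fl(1-t)>0$. Then $J$ has multiplicative reduction at $\fl$, and $J[p]$ is finite at $\fl$ for every prime $p\mid m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a prime $\ell$ not divisible by $\fl$. The $\ell$-adic Tate module of the family is lisse on $\PP^1\setminus\{0,1,\infty\}$ over $\Z[1/N\ell]$. By Abhyankar's lemma (see \cite{Beck}), if $t$ meets the section $e\in\{0,1,\infty\}$ at $\fl$ with multiplicity $m$, then the image of inertia is topologically generated by a conjugate of $T_e^m$. If $t$ meets none of them, inertia acts trivially. The order of $T_\infty$ is the denominator of $\alpha$, and for $\beta\ne0$ the order of $T_1$ is the denominator of $\beta$. Part (i) follows from the criterion of N\'eron--Ogg--Shafarevich.

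For (ii), note that when $\beta=0$ the substitution $u\mapsto1-u$, $w\mapsto\pm w$ identifies $X_t$ with $X_{1-t}$, and $T_1$ is a non-trivial unipotent element. So it suffices to treat $m=v_\fl(t)>0$. Take the model $uu'=t$ of the projective line. Its special fibre has two components, which meet in a node of thickness $m$, and the four branch points reduce to distinct smooth points. We have
\[
g=(1-u')^{-i}(1-u)^j(1-t)^{-k},
\]
which is a unit at the node and at the generic points of both components. As $\fl\nmid N$, the normalization of this model in $X_t$ is semistable and is \'etale over the node. So all its nodes have thickness $m$.

Consequently $\Jac(X_t)$ is semistable at $\fl$ and its monodromy pairing is divisible by $m$. Let $\tau$ be its toric rank and let $p\mid m$. The component group then has $p$-torsion of order $p^\tau$ \cite[IX, \S\S11--12]{SGA}. Hence the $p$-torsion of the N\'eron model, which is quasi-finite, separated and flat, has the same rank on both fibres. It is therefore finite, and so is the schematic closure of $J[p]$ in it.

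Finally, $J$ is semistable, and it does not have good reduction because $T_0^m\neq1$. The character group of its toric part is a non-zero torsion-free $\cO_E$-module, so it has rank $\dim J$.
\end{proof}

The following lemma also covers the primes dividing $N$.

\begin{lemma}\label{wild}
Let $\fl$ be any prime of $F$ at which $J$ does not have potentially good reduction. Then either $v_\fl(t)>0$, or $\beta=0$ and $v_\fl(1-t)>0$.
\end{lemma}

\begin{proof}
We work over the completion of $\overline{F}_\fl$. Let $\mathcal G$ be the dual graph of the stable reduction of $X_t$. Since $P$ has a non-trivial toric part, some non-zero cycle in $H_1(\mathcal G,\mathbb C)$ transforms under $\langle\sigma\rangle$ by a faithful character. Let $e$ be an edge in its support. Then $e$ does not disconnect $\mathcal G$. The stabilizer of $e$ has odd order, so it preserves the orientation of $e$. It therefore lies in the kernel of the character, and is trivial.

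The points of $X_t$ reducing to the node $e$ form an open annulus \cite{BL}, whose $N$ translates are disjoint. It maps isomorphically onto an annulus $\mathcal A$ in the $u$-line, over which the cover \eqref{curve} is split. Thus $g$ is an $N$-th power on $\mathcal A$. The complement of $\mathcal A$ consists of two closed discs, and the divisor of $g$ has degree divisible by $N$ on each of them.

Suppose that one of the discs, say $D$, contains no branch point. The cover is then \'etale over $D\cup\mathcal A$ and split over $\mathcal A$. Gluing in $N$ copies of the complement of $D$ gives an \'etale cover of $\PP^1$, which must be trivial. So the preimage of $D$ consists of $N$ disjoint discs, and $e$ disconnects $\mathcal G$. This is a contradiction.

Hence $\mathcal A$ divides $\{0,t,1,\infty\}$ into two non-empty sets, on each of which the orders of $g$ add up to $0$ modulo $N$. None of $i$, $j$, $i+j$ is divisible by $N$, and $N\mid j-i$ only if $\beta=0$. So either $\mathcal A$ separates $\{0,t\}$ from $\{1,\infty\}$, which forces $v_\fl(t)>0$, or $\beta=0$ and $\mathcal A$ separates $\{1,t\}$ from $\{0,\infty\}$, which forces $v_\fl(1-t)>0$.
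\end{proof}

\subsection{Modularity results}
We use two known theorems. The first is due to Freitas, Le Hung and Siksek \cite[Theorem 5]{FLS}.

\begin{theorem}\label{FLS}
Over a totally real field $F$, all but finitely many $\overline F$-isomorphism classes of elliptic curves are modular.
\end{theorem}

The second is a special case of \cite[Th\'eor\`eme 3.2.2]{BD}, which rests on work of Kisin, Gee, and Barnet-Lamb, Gee and Geraghty. Compare \cite[Theorem 2]{FLS}.

\begin{theorem}\label{MLT}
Let $J$ be an abelian variety with real multiplication over a totally real field $F$, and let $\ell$ be an odd prime. Suppose that $\rep_{J,\ell}$ is modular, and that its restriction to $G_{F(\zeta_\ell)}$ is irreducible with projective image of order greater than $60$. Then $J$ is modular.
\end{theorem}

The idea of propagating modularity along congruences between hypergeometric families is Darmon's \cite{D1}, and we use Faltings' theorem to discard the fibres with small image as in \cite{FLS}. An auxiliary prime $s$ ensures that all the curves which arise have genus at least $2$.

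\begin{lemma}\label{modular}
Let $K$ be totally real and let $r$ be an odd prime. Let $\beta$ be either $0$ or $1/q$, where $q\ne r$ is an odd prime. There are a totally real field $F\supseteq K$ and a finite set $\mathcal T\subset K$ containing $0$ and $1$ such that, for all $t\in K\setminus\mathcal T$, the variety $J_{1/r,\beta}(t)$ has real multiplication over $F$ and is modular over $F$.
\end{lemma}

\begin{proof}
Put $q=1$ if $\beta=0$. Fix a prime $s>1100$ not dividing $qr$, and let $F=K(\cos(2\pi/3qrs))$. Consider the following chain of parameters:
\[
\big(\tfrac13,0\big)\xrightarrow{\ s\ }
\big(\tfrac13+\tfrac1s,0\big)\xrightarrow{\ 3\ }
\big(\tfrac1s,0\big)\xrightarrow{\ r\ }
\big(\tfrac1r+\tfrac1s,0\big)\xrightarrow{\ q\ }
\big(\tfrac1r+\tfrac1s,\beta\big)\xrightarrow{\ s\ }
\big(\tfrac1r,\beta\big).
\]
The arrow labelled $q$ is omitted if $\beta=0$. The first family consists of elliptic curves, and its $j$-invariant is non-constant because $T_0$ has infinite order. By Theorem \ref{FLS}, all but finitely many of its fibres are modular over $F$. We show that this property passes along each arrow. Let $J$ and $J'$ be the families at the tail and the head of an arrow labelled $\ell$.

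\textbf{Step (1): the congruence.} The parameters of $J$ and $J'$ differ by fractions with denominator $\ell$. By Lemma \ref{monodromy}, the corresponding traces of $T_0,T_1,T_\infty$ agree in $\overline\F_\ell$. After removing the terms with denominator $\ell$, the parameters for the five arrows become
\[
\big(\tfrac13,0\big),\quad\big(\tfrac1s,0\big),\quad\big(\tfrac1s,0\big),\quad\big(\tfrac1r+\tfrac1s,0\big),\quad\big(\tfrac1r,\beta\big).
\]
In each case the traces of $T_1$ and $T_\infty$ are distinct in $\overline\F_\ell$. By Remark \ref{rigid}, the two mod $\ell$ representations of $\pi_1(\PP^1_F\setminus\{0,1,\infty\})$ are irreducible and isomorphic on the geometric fundamental group. By Schur's lemma they differ by a character of $G_F$. So $\rep_{J'(t),\ell}$ is a twist of $\rep_{J(t),\ell}$ for every $t$, and it is modular whenever $J(t)$ is.

\textbf{Step (2): fixed points.} Let $\Gamma\subset\mathrm{PGL}_2(\overline\F_\ell)$ be the projective geometric monodromy group. The images of $T_0,T_1,T_\infty$ in $\Gamma$ have odd order, and they are non-trivial by irreducibility. One of them has order divisible by $s$, namely $T_0$ if $\ell=s$ and $T_\infty$ otherwise.

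As $\Gamma$ is irreducible and generated by elements of odd order, each of its orbits on $\PP^1(\overline\F_\ell)$ has at least $3$ points. An element of order $s$ fixes at most two points, so each orbit has at least $s$ points. The fixed points of the conjugates of an element $\gamma\ne1$ cover an orbit, so the conjugacy class $\gamma^\Gamma$ has at least $s/2$ elements.

Call a subgroup $H\subseteq\Gamma$ \emph{small} if it is the stabilizer of a point of $\PP^1(\overline\F_\ell)$ or has order at most $60$. If $H$ is small, then each $\gamma\neq1$ fixes a proportion at most $120/s$ of $\Gamma/H$. Indeed, this proportion is at most $2/s$ in the first case, and equals $|\gamma^\Gamma\cap H|/|\gamma^\Gamma|$ in the second.

\textbf{Step (3): the genus.} Let $F'$ be a finite extension of $F(\zeta_\ell)$ over which the projective arithmetic monodromy group equals $\Gamma$. A small subgroup $H$ defines a geometrically connected cover $Y_H\to\PP^1_{F'}$ of degree $n=[\Gamma:H]$, branched only over $0,1,\infty$. Each $T_e$ has at most $n/3+120n/s$ cycles on $\Gamma/H$. The one whose order is divisible by $s$ has at most $n/s+120n/s$ cycles, because a point in a cycle of length less than $s$ is fixed by its power of order $s$. The Riemann--Hurwitz formula gives
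\[
2\,\mathrm{genus}(Y_H)-2\ \ge\ n\Big(\frac13-\frac{361}{s}\Big)>0 .
\]
By Faltings' theorem \cite{Fa}, $Y_H(F')$ is finite. Hence, for all but finitely many $t\in K$, the projective image of $\rep_{J'(t),\ell}(G_{F'})$ lies in no small subgroup. If moreover $J(t)$ is modular, Step (1) and Theorem \ref{MLT} show that $J'(t)$ is modular.
\end{proof}

\subsection{Irreducibility of mod $p$ representations}
For the rest of this section, fix a totally real field $F$, a finite set $S$ of primes of $F$, and an integer $d\ge1$. We call $(J,p)$ a \emph{Frey pair} if $J/F$ is an abelian variety of dimension $d$ with real multiplication, $p$ is a prime, and $J[p]$ is finite at every prime outside $S$. The constants $c_1,c_2,c_3$ below depend only on $F$, $S$ and $d$.

The first part of the next lemma is the argument with isogeny characters of Momose, David, and Freitas and Siksek \cite{FS}. It is applied to Frey varieties in \cite{BCDF}.

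\begin{lemma}\label{red}
There are constants $c_1,c_2$ such that the following hold for every Frey pair with $p>c_1$.
\begin{enumerate}
\item If $\rep_{J,p}$ is reducible, then $p\le(\N\fl)^{c_2}$ for every prime $\fl$ at which $J$ has potentially good reduction.
\item If $\rep_{J,p}$ is irreducible, then so is its restriction to $G_{F(\zeta_p)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $c_1\ge5$ large enough that $p$ is unramified in $F$ and lies below no prime of $S$. By Raynaud's theorem \cite[Corollaire 3.4.4]{Ray}, each character of inertia occurring in $\rep_{J,p}$ at a prime above $p$ is a product of fundamental characters with exponents $0$ or $1$.

(i) Let $\theta,\theta'$ be the constituents of $\rep_{J,p}$, so that $\theta\theta'$ is the cyclotomic character. The variety $J$ is semistable over $F(J[15])$ \cite[IX, 4.7]{SGA}. Hence, with $M=2\,|\mathrm{GL}_{2d}(\Z/15\Z)|$, the characters $\theta^M$ and $\theta'^M$ are unramified at every place not above $p$, including the real places.

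Write $e_\tau\in\{0,1\}$ for the exponents of $\theta$ at the primes above $p$. They are indexed by the embeddings $\tau:F\to\overline\Q\subset\overline\Q_p$. Class field theory gives
\[
\prod_\tau\tau(\epsilon)^{Me_\tau}\equiv1\qquad\text{for all }\epsilon\in\cO_F^*,
\]
modulo a prime above $p$. For each non-constant vector $(e_\tau)$, Dirichlet's unit theorem provides a unit for which the left-hand side is different from $1$, and this bounds $p$. After enlarging $c_1$, we may therefore assume that $(e_\tau)$ is constant. Exchanging $\theta$ and $\theta'$ if necessary, we may assume that it is zero. Then $\theta^{Mh}=1$, where $h$ is the class number of $F$.

Let $\fl$ be a prime of potentially good reduction. We may assume that $\fl\nmid p$. Let $\phi\in G_{F_\fl}$ be a lift of Frobenius. By \cite[Theorem 3]{ST}, its characteristic polynomial on $T_p(J)$ has integer coefficients, and roots of absolute value $(\N\fl)^{1/2}$. So $\det(\phi^{Mh}-1\mid T_p(J))$ is a non-zero integer of absolute value at most $(1+(\N\fl)^{Mh/2})^{2d}$. It is divisible by $p$, since $\theta(\phi)^{Mh}=1$. This proves (i).

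(ii) If the restriction is reducible, then $\rep_{J,p}$ is induced from the quadratic subextension of $F(\zeta_p)/F$, which is ramified at the primes above $p$. Let $\psi,\psi'$ be the characters of inertia at such a prime. A generator of tame inertia has trace $0$, so $(\psi/\psi')^2=1$.

Write $\psi$ and $\psi'$ as powers of a fundamental character of some level $n$. Their product is the cyclotomic character, so their exponents have complementary digits in base $p$. It follows that $p^n-1$ divides $2\sum_{m=0}^{n-1}\pm p^m$ for some choice of signs. This integer is non-zero and has absolute value at most $2(p^n-1)/(p-1)$, a contradiction.
\end{proof}

\subsection{Level lowering}
The following combines results of Fujiwara \cite{Fu}, Jarvis \cite{Ja} and Rajaei \cite{Ra}. It can also be obtained from \cite[Th\'eor\`eme 3.2.2]{BD}.

\begin{theorem}\label{LL}
Let $(J,p)$ be a Frey pair, where $p\ge7$ is unramified in $F$ and lies below no prime of $S$. Suppose that $J$ is modular and that $\rep_{J,p}$ is irreducible on $G_{F(\zeta_p)}$. Then $\rep_{J,p}$ arises from a Hilbert newform of parallel weight $2$ whose level is supported on $S$ and divides the conductor of $J$.
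\end{theorem}

We apply it through the usual comparison of traces, which goes back to Mazur.

\begin{lemma}\label{irred}
There is a constant $c_3$ with the following property. Let $(J,p)$ be a Frey pair with $p>c_1$, such that $J$ is modular and $\rep_{J,p}$ is irreducible. Then $p\le(\N\fl)^{c_3}$ for every prime $\fl\notin S$ at which $J$ has multiplicative reduction.
\end{lemma}

\begin{proof}
The conductor exponents of $J$ are bounded in terms of $F$ and $d$ \cite{BK}. By Lemma \ref{red} (ii) and Theorem \ref{LL}, the representation $\rep_{J,p}$ arises from a newform $\ff$ in a finite set depending only on $F$, $S$ and $d$.

We may assume that $\fl\nmid p$. Frobenius at $\fl$ acts on the character group of the torus through a root of unity in $E$, that is, by $\pm1$. Hence its trace in $\rep_{J,p}$ is $\pm(\N\fl+1)$, and $p$ divides the norm of $a_\fl(\ff)\mp(\N\fl+1)$. Every conjugate of $a_\fl(\ff)$ has absolute value at most $2(\N\fl)^{1/2}$ \cite{Bl}. So this norm is non-zero, and its absolute value is at most $(\N\fl)^{3D}$, where $D$ is the degree of the coefficient field of $\ff$.
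\end{proof}

\section{Signature $(p,q,r)$}\label{pqr}
In this section $(x,y,z)\in\cO_K^3$ is a non-trivial primitive solution of $Ax^p+By^q=Cz^r$. We take $F$ and $\mathcal T$ from Lemma \ref{modular} with $\beta=1/q$, and let $S$ be the set of primes of $F$ dividing $ABCqr$. None of these depends on $p$ or on the solution.

\subsection{Frey variety}
Put
\[
t=\frac{Ax^p}{Cz^r},\qquad\text{so that}\qquad 1-t=\frac{By^q}{Cz^r},
\]
and let $J=J_{1/r,1/q}(t)$, viewed over $F$. Its dimension is $d=(q-1)(r-1)/2$.

\begin{lemma}\label{frey1}
The pair $(J,p)$ is a Frey pair. Moreover:
\begin{enumerate}
\item $J$ has multiplicative reduction at every $\fl\notin S$ dividing $x$;
\item $J$ has potentially good reduction at every $\fl\nmid Ax$;
\item $J$ is modular if $x$ is not a unit and $p$ is sufficiently large in terms of $\mathcal T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fl\notin S$. If $\fl\mid x$, then $v_\fl(t)$ is a positive multiple of $p$, and Lemma \ref{tame} (ii) applies. If $\fl\mid y$, then $v_\fl(1-t)$ is a positive multiple of $q$. If $\fl\mid z$, then $v_\fl(t)$ is a negative multiple of $r$. In these two cases, and when $\fl\nmid xyz$, Lemma \ref{tame} (i) gives good reduction. This proves the first assertion and (i).

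If $\fl\nmid Ax$ then $v_\fl(t)\le0$, so (ii) follows from Lemma \ref{wild}. If $x$ is not a unit, then $t$ has valuation at least $p$ at some prime of $K$. For large $p$ this implies $t\notin\mathcal T$, which gives (iii).
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
\begin{proof}
If $x$ is a unit, then alternative (ii) holds. Otherwise we take $p_0\ge c_1$ large enough that $J$ is modular. Choose $\delta>0$ with
\[
\delta\,[F:K]\max(c_2,c_3)<1 .
\]
Let $\fl$ be a prime of $F$ above a prime of $K$ of norm at most $p^\delta$. Then $(\N\fl)^{c_2}<p$ and $(\N\fl)^{c_3}<p$.

\textbf{Case (1):} Suppose that $\rep_{J,p}$ is reducible. By Lemma \ref{red} (i), $J$ does not have potentially good reduction at $\fl$. By Lemma \ref{frey1} (ii), $\fl$ divides $Ax$. This holds for every such $\fl$, which is alternative (i).

\textbf{Case (2):} Suppose that $\rep_{J,p}$ is irreducible. Assume that $\fl\nmid Aqr$ and $\fl\mid x$. By primitivity $\fl\nmid BC$, so $\fl\notin S$. By Lemma \ref{frey1} (i), $J$ has multiplicative reduction at $\fl$, which contradicts Lemma \ref{irred}. Hence alternative (ii) holds.
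\end{proof}

\subsection{Proof of Theorem \ref{coeff}}
\begin{proof}
Fix a prime $\fl'$ of $K$ dividing $BC$, and take $p>p_0$ with $p^\delta\ge\max(\N\fl,\N\fl')$. By primitivity $\fl'\nmid Ax$, so alternative (i) of Theorem \ref{main1} fails. Alternative (ii) then gives $\fl\nmid x$.
\end{proof}

\subsection{Proof of Theorem \ref{FC}}
\begin{proof}
Enlarge $p_0$ so that $p_0^\delta\ge\max(\ell_1,\ell_2)$. If $n$ has a prime factor $p>p_0$, then $(x^{n/p},y,z)$ is a solution of signature $(p,q,r)$ which violates both alternatives of Theorem \ref{main1}. So $n$ has a divisor $m$ which is either $4$ or an odd prime at most $p_0$. For each of these finitely many $m$ we have
\[
\frac1m+\frac1q+\frac1r\le\frac13+\frac13+\frac15<1 .
\]
By Theorem \ref{DG}, there are finitely many possibilities for $(x^{n/m},y,z)$. Since $|x|\ge2$, each arises from finitely many pairs $(x,n)$.
\end{proof}

\section{Signatures $(p,p,r)$ and $(2p,2p,r)$}
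Now let $(x,y,z)\in\cO_K^3$ be a non-trivial primitive solution of $Ax^p+By^p=Cz^r$. We take $F$ and $\mathcal T$ from Lemma \ref{modular} with $\beta=0$, and let $S$ be the set of primes of $F$ dividing $ABCr$.

\subsection{Frey variety}
Put $t=Ax^p/Cz^r$ and $J=J_{1/r,0}(t)$, of dimension $d=(r-1)/2$. This plays the role of Darmon's even Frey variety $J_r^+$ in \cite{D2}.

\begin{lemma}\label{frey2}
The pair $(J,p)$ is a Frey pair. Moreover:
\begin{enumerate}
\item $J$ has multiplicative reduction at every $\fl\notin S$ dividing $xy$;
\item $J$ has potentially good reduction at every $\fl\nmid ABxy$;
\item $J$ is modular if $xy$ is not a unit and $p$ is sufficiently large in terms of $\mathcal T$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $1-t=By^p/Cz^r$. Let $\fl\notin S$. If $\fl\mid xy$, then one of $v_\fl(t)$ and $v_\fl(1-t)$ is a positive multiple of $p$, and Lemma \ref{tame} (ii) applies because $\beta=0$. Otherwise Lemma \ref{tame} (i) gives good reduction. Part (ii) follows from Lemma \ref{wild}. For (iii), one of $t$ and $1-t$ has valuation at least $p$ at some prime of $K$, so $t\notin\mathcal T$ when $p$ is large.
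\end{proof}

\subsection{Proof of Theorem \ref{main2}}
\begin{proof}
We may assume that $xy$ is not a unit, and we choose $p_0$ and $\delta$ as in Section \ref{pqr}. If $\rep_{J,p}$ is reducible, then Lemmas \ref{red} (i) and \ref{frey2} (ii) give alternative (i). If it is irreducible, then Lemmas \ref{irred} and \ref{frey2} (i) give alternative (ii), since a prime dividing $xy$ cannot divide $C$.
\end{proof}

\subsection{Proof of Theorem \ref{ppr}}
\begin{proof}
Take $p>p_0$ with $p^\delta\ge r$. Alternative (i) of Theorem \ref{main2} fails because $r\nmid xy$, and alternative (ii) fails because $2\mid xy$.
\end{proof}

\subsection{Proof of Theorem \ref{even}}
\begin{proof}
Let $(x,y,z)$ be a non-trivial primitive solution of $Ax^{2p}+By^{2p}=Cz^r$. The residue field of $\fP$ is $\F_2$ and $\fP\nmid ABC$, so $\fP$ divides exactly one of $x,y,z$. If $\fP\mid z$, then
\[
-AB\equiv(Ax^p/y^p)^2\pmod{\fP^r},
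\]
contrary to hypothesis. Hence $\fP\mid xy$.

We apply Theorem \ref{main2} to $(x^2,y^2,z)$. Fix a prime $\fl\mid C$, and take $p>p_0$ with $p^\delta\ge\N\fl$. Alternative (i) fails because $\fl\nmid ABxy$ by primitivity. Alternative (ii) fails because $\fP\nmid ABr$ and $\fP\mid xy$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{evenQ}}
\begin{proof}
Since $r\ge3$, the odd integer $-AB$ is a square modulo $2^r$ exactly when $8\mid A+B$. So Theorem \ref{even} applies with $K=\Q$. If $p$ is a prime factor of $n$, then $(x^{n/p},y^{n/p},z)$ is a solution of signature $(2p,2p,r)$, and hence $p$ is bounded. For each of the remaining primes $p$ we have $1/p+1/r<1$, so Theorem \ref{DG} leaves finitely many such triples. As in the previous proof, $xy$ is even. Each triple therefore arises from finitely many $(x,y,n)$.
\end{proof}

\section{Computability of the constants}
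The constants $c_1$ and $c_2$ are computed from $S$, $d$, and the discriminant, class number and units of $F$. The constant $c_3$ requires only an upper bound for the dimension of a space of Hilbert cusp forms of known level. The exponent $\delta$ in Theorems \ref{main1} and \ref{main2} is therefore effectively computable.

The constant $p_0$ depends also on the set $\mathcal T$ of Lemma \ref{modular}. The finiteness of this set comes from Faltings' theorem, both in Step (3) and in Theorem \ref{FLS}, so our $p_0$ is not effective. The set $\mathcal T$ is used only to prove that the Frey variety is modular. Consequently, whenever the varieties $J_{1/r,\beta}(t)$ attached to solutions over $K$ are known to be modular, the bounds on $p$ in Theorems \ref{main1}, \ref{coeff}, \ref{main2}, \ref{ppr} and \ref{even} are effective.

\end{document}
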